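\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}

\title[Full dimensional tori with polynomial decay]{Full dimensional tori with polynomial decay for the derivative nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

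\begin{document}

\begin{abstract}
We study the equation
$$\ii\partial_tu+\partial_{xx}u-V\ast u+\ii|u|^2\partial_xu=0$$
on the circle. For every $M>6$ and almost every potential $V$, we construct full dimensional invariant tori with actions $I_n\sim|n|^{-M}$. More generally, every small initial datum of sufficient Sobolev regularity gives an almost periodic solution for most potentials. The proof covers general analytic derivative nonlinearities. It also covers the semilinear equation with a bounded random multiplier, where $M>4$ suffices. This answers a question of Kuksin for these equations.
\end{abstract}
\maketitle

\section{Introduction}

In a nearly integrable system with finitely many degrees of freedom, most orbits lie on invariant tori of maximal dimension. For a PDE on the circle, the corresponding objects are tori on which every Fourier mode is excited. For non-integrable equations, such tori have so far been found only with amplitudes that decay faster than every power. We construct them with polynomial decay, and we allow a derivative in the nonlinearity.

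We write $u=\sum_{n\in\Z}u_ne^{\ii nx}$ and $\la n=\max\{1,|n|\}$, and we give $\T^\Z$ the product topology.

\begin{defn}\label{def}
A function $\R\to H^1(\T)$ is almost periodic if it is a uniform limit of trigonometric polynomials. A full dimensional invariant torus with actions $I_n>0$ and frequencies $\omega\in\R^\Z$ is the image of a continuous injection $U:\T^\Z\to H^1(\T)$ such that, for every $\varphi$, the function $t\mapsto U(\varphi+t\omega)$ is a solution and
$$\tfrac12I_n\le|U_n(\varphi)|^2\le2I_n,\qquad n\in\Z.$$
\end{defn}

\subsection{Context and background}
KAM theory for PDEs began with quasi-periodic solutions of equations with bounded nonlinearities \cite{Kuk93}. Kuksin \cite{Kuk97} extended it to unbounded perturbations. Liu and Yuan \cite{LY10,LY11} reached the critical order, at which the nonlinearity has just one derivative fewer than the linear part. The basic example is
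\begin{equation}\label{dnls}
\ii\partial_tu+\partial_{xx}u-V\ast u+\ii|u|^2\partial_xu=0,\qquad (V\ast u)_n=\sigma_nu_n.
\end{equation}
Wu and Yuan \cite{WY26} recently found tori of \eqref{dnls} with all modes excited, for a set of $\sigma\in\prod_n[0,1/\la n]$ of positive probability. They point out that this extends to almost every $\sigma$. Their scheme adds two modes at each step, and the actions decay super-exponentially. They also recall the following problem of Kuksin \cite[Problem 7.1]{Kuk04}.

\smallskip
\emph{Do Hamiltonian PDEs have full dimensional KAM tori with $I_n\sim|n|^{-M}$ for some $M>0$?}

\subsection{Statement of the main result}
Let $\Sigma=\prod_n\Sigma_n$ be a product of compact intervals, and let $\PP$ be the product of their normalized Lebesgue measures.

\begin{thm}\label{A}
Let $M>6$ and $\Sigma_n=[0,1/\la n]$. For almost every $\sigma\in\Sigma$ and all sufficiently large $j\in\mathbb N$, equation \eqref{dnls} has a full dimensional invariant torus with actions $I_n=4^{-j}\la n^{-M}$ and rationally independent frequencies.
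\end{thm}

This follows from a statement about arbitrary initial data for the equation
\begin{equation}\label{eq}
\ii\partial_tu+\partial_{xx}u-V\ast u+\ii f_1(|u|^2)\partial_xu+\ii f_2(|u|^2)u^2\partial_x\bar u+f_3(|u|^2)u=0.
\end{equation}
Here $f_1,f_2,f_3$ are real analytic near $0$ and $f_1(0)=f_3(0)=0$. This class contains the nonlinearities $\ii\partial_x(f(|u|^2)u)$, for which an extension was anticipated in \cite{WY26}. We assume that
$$\Sigma_n\subset[-1,1],\qquad|\Sigma_n|\ge c_0\la n^{-b}\qquad\text{for some }c_0>0,\ b\ge0,$$
and we put
$$s_*=\kappa+\max\Big\{2,\,1+\frac{3b}2\Big\},\qquad
\kappa=\begin{cases}0&\text{if }f_1=f_2=0,\\ 1/2&\text{otherwise, if $f_1$ is linear and $f_2$ is constant},\\ 1&\text{in all other cases.}\end{cases}$$
Fix $s>s_*$, $1\le q\le\infty$ and an even subadditive function $a:\Z\to[0,\infty)$, for example $a=0$ or $a(n)=|n|$. Let $\ell^q_{s,a}$ be the space with norm
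$$\|u\|=\big\|(\la n^se^{a(n)}u_n)_n\big\|_{\ell^q}.$$
For $q=2$ and $a=0$ this is $H^s(\T)$.

\begin{thm}\label{B}
There are $c,\epsilon_*>0$ with the following property. Let $0<\epsilon<\epsilon_*$ and $\|u^0\|\le\epsilon$. Then there is a set $\Pi\subset\Sigma$ with $\PP(\Pi)\ge1-\epsilon^c$ such that, for every $\sigma\in\Pi$, there exist $\omega\in\R^\Z$ and a continuous map $U:\T^\Z\to H^1(\T)$ satisfying:
\begin{enumerate}
\item[(i)] $U(0)=u^0$, and $t\mapsto U(\varphi+t\omega)$ solves \eqref{eq} for every $\varphi$.
\item[(ii)] $\big\|(|U_n(\varphi)|-|u^0_n|)_n\big\|\le\epsilon^{1+c}$ for every $\varphi$.
\item[(iii)] $\sup_n|\omega_n-n^2-\sigma_n-\bar\omega n|\le\epsilon^c$ for some $|\bar\omega|\le\epsilon^c$. Moreover $\sum k_n\omega_n\ne0$ for every finitely supported $k\in\Z^\Z\setminus\{0\}$ with $\sum nk_n=0$. If $f_1$ is linear, the condition $\sum nk_n=0$ can be dropped.
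\item[(iv)] If $q=\infty$ and $\la n^se^{a(n)}|u^0_n|\ge\epsilon/2$ for all $n$, then $\varphi\mapsto(\arg U_n(\varphi))_n$ is a homeomorphism of $\T^\Z$. In particular $U(\T^\Z)$ is a full dimensional invariant torus with actions $|u_n^0|^2$.
\end{enumerate}
\end{thm}

Solutions with $\partial_xu\in L^\infty$ are unique, by the $L^2$ energy estimate for the difference of two of them. So for $\sigma\in\Pi$ the solution with datum $u^0$ is global and almost periodic, and its norm stays below $2\epsilon$. For \eqref{dnls} with $b=1$ we have $s_*=3$. For the semilinear equation with $\Sigma_n=[0,1]$ we have $s_*=2$, which gives $I_n\sim|n|^{-M}$ for every $M>4$.

\begin{cor}\label{C}
Let $\mathfrak m$ be a Borel probability measure on the ball $\|u^0\|\le\epsilon$, with the product topology. For all $\sigma$ outside a set of probability at most $\epsilon^{c/2}$, the conclusions (i)--(iv) hold for a set of initial data of $\mathfrak m$-measure at least $1-\epsilon^{c/2}$.
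\end{cor}

\subsection{Historical remarks on almost periodic solutions}
Bourgain \cite{Bou96} and P\"oschel \cite{Pos02} obtained almost periodic solutions as limits of quasi-periodic ones, with very fast decay. Bourgain \cite{Bou05} then treated all modes at once for the quintic NLS with a convolution potential, and reached $I_n\sim e^{-c\sqrt{|n|}}$. This was improved in \cite{CLSY18,BMP21}. The slowest decay obtained so far is $e^{-c\ln^\varsigma|n|}$ with $\varsigma>2$, due to Cong \cite{Con24}. Biasco, Massetti and Procesi \cite{BMP23} found almost periodic solutions of finite regularity, on tori supported on a sparse set of modes. Biasco, Corsi, Gentile and Procesi \cite{BCGP24} proved the analogue of Corollary \ref{C} for Gevrey data of the quintic NLS. The idea of parametrizing the tori by the initial datum is theirs.

Without external parameters, infinite dimensional tori were constructed for NLS in \cite{BGR24,BP26}, for a perturbed mKdV equation in \cite{WY26b}, and for generalized Benjamin--Ono equations in \cite{Hua26}. These tori are either sparse or have super-exponential decay.

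In the negative direction, Tong and Li \cite{TL26} constructed a potential that satisfies Bourgain's Diophantine condition and for which tori with polynomial decay of the quintic NLS do not persist. So that condition alone cannot yield Theorem \ref{B}. To our knowledge, Theorem \ref{B} is the first persistence result for full dimensional tori with polynomial decay, even for the semilinear equation.

\subsection{Obstacle and strategy}
\subsubsection{About the small divisors}
With polynomial decay, the coefficient $X_k$ of $e^{\ii k\cdot\theta}$ has size about $\prod\la n^{-s|k_n|}$. A Diophantine bound for $k\cdot\omega$ has the same form, so each division costs a fixed amount of regularity in all factors at once.

We impose no Diophantine condition. Instead we measure the perturbation by $(\sum_k|X_k|^p)^{1/p}$ with $p<1/2$, uniformly on a small cube of potentials. Cut the cube into subcubes that are smaller by a factor $\lambda$. A given $k$ is resonant on a proportion of about $\lambda$ of them. Hence, on most subcubes, the resonant terms together are smaller than the perturbation by a factor of about $\lambda^{1/p}$. We leave these terms in the perturbation and eliminate the others. Shrinking the domain of the actions, as in Arnold's proof \cite{Arn63}, costs a factor $\lambda^{-1}$. What remains is better than $\lambda$ exactly when $p<1/2$.

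The use of moments of order $p<1$ is inspired by Aizenman and Molchanov \cite{AM93}. Such moments also appear in \cite{TL26}, for a single normal form step.

\subsubsection{About the derivative and the high modes}
We remove the derivative before the iteration, by the classical gauge transformation \cite{HO92,Her06} and a normal form in the manner of Shatah \cite{Sha85}. These maps are not symplectic, so we use the reversibility of \eqref{eq} instead. We then remove exactly all terms that are far from resonance for $\partial_{xx}$, following an idea of Koch \cite{Koc99}. In the remaining terms the largest modes are controlled by the others, as in \cite{Bou93,Bou05}. This makes the above quasi-norm finite.

\subsection{Remarks and outlook}
Definition \ref{def} is Bourgain's notion of a full dimensional torus. In \cite{BP26} such tori are called maximal. The tori of \cite{BP26,WY26} are not shown to satisfy its two-sided bound, and their dimension is defined through symplectic deformations. We do not discuss that notion.

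We do not claim that $s_*$ is optimal. Heuristically, a resonance has width comparable to the square root of its coefficient \cite{Chi79}. This suggests that $M=4$ is the true threshold for a general analytic nonlinearity. We reach every $M>4$ only in the semilinear case with $b\le2/3$, and we prove nothing below it. The problem for a fixed potential, such as $V=0$, remains open.

Section \ref{s2} sets up the norms and states the preliminary normal form. Sections \ref{s3}--\ref{s5} carry out the iteration, Section \ref{s6} estimates the measure, and Section \ref{s7} proves the theorems. The preliminary normal form is constructed in Section \ref{s8}. Constants $C$ depend only on $f_1,f_2,f_3,s,a,q,b,c_0$, and $\epsilon$ is always small in terms of these.

\section{Some functional analysis}\label{s2}

We begin with a reduction. Give sequences the product topology and let $U$ range over $C(\T^\Z,H^1)$. The quadruples $(u^0,\sigma,\omega,U)$ satisfying (i)--(iv) form a Borel subset of a Polish space. Its projection to the pairs $(u^0,\sigma)$ is analytic, hence universally measurable, and Fubini's theorem applies to it. So Corollary \ref{C} follows from Theorem \ref{B} by Markov's inequality.

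We may also assume $b\ge2/3$, since this does not change $s_*$. Cut each $\Sigma_n$ into equal intervals of length between $c_0\la n^{-b}$ and $2c_0\la n^{-b}$, and condition on the intervals that contain the $\sigma_n$. By Fubini's theorem, \emph{we may assume that $|\Sigma_n|\to0$}. The sup norm then induces the product topology on $\Sigma$.

\subsection{The resonant normal form}
Let $E=\ell^q_{s,a}\times\ell^q_{s,a}$ with the maximum norm, and let $e_n$ be the coordinate vectors. A point $z=(z^+,z^-)\in E$ is \emph{real} if $z^-_n=\overline{z^+_n}$ for all $n$, and we then identify it with $z^+$. Put
$$Sz=(z^-,z^+),\qquad(R_\psi z)_n^\pm=e^{\mp\ii\psi_n}z_n^\pm,\qquad\bn=(n)_{n\in\Z},\qquad\bn^2=(n^2)_{n\in\Z}.$$
Thus $R_{\beta\bn}$ is a translation in $x$.

A tuple $\bj=((\iota_1,n_1),\dots,(\iota_d,n_d))\in(\{\pm\}\times\Z)^d$ has \emph{degree} $d$, \emph{charge} $\sum\iota_i$ and \emph{output} $n=\sum\iota_in_i$. Write $z^\bj=\prod z^{\iota_i}_{n_i}$. A \emph{series} $A=(A_n)_n$ has the form $A_n(z)=\sum A(\bj)z^\bj$, where $\bj$ has output $n$ and a fixed charge. The coefficients are holomorphic in $\sigma$ on the ball $\|\sigma\|_\infty<2$ of complex $\ell^\infty$, and are real for real $\sigma$. A series is \emph{scalar} if it has charge $0$ and $A_n=0$ for $n\ne0$. A series of charge $1$ is identified with the map $z\mapsto(A(z),A(Sz))$, which commutes with translations. Define
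$$W(\bj)=\Big(\frac{\la{n_1}\cdots\la{n_d}}{\la n}\Big)^\kappa,\qquad\Delta(\bj)=\sum_i\iota_in_i^2-n^2.$$
Let $\B$ be the class of series with $|A(\bj)|\le K^{d+1}W(\bj)$ for some $K$, uniformly in $\sigma$. Since $s-\kappa>1$, the space $\ell^q_{s-\kappa,a}$ is a convolution algebra. So a series in $\B$ defines a holomorphic map into $\ell^q_{s,a}$ near $z=0$. We call $\bj$ \emph{resonant} if $|\Delta(\bj)|\le4(d+1)$.

\begin{prop}\label{NF}
There are series $\Psi=z+O(z^3)$ and $Z=O(z^3)$ of charge $1$, and scalar series $\nu,B=O(z^2)$, all in $\B$, with the following properties. The series $Z$ and $\nu$ contain only resonant monomials, $\nu\circ S=\nu$ and $B\circ S=-B$. If $\sigma\in\Sigma$ and $(y,\beta)$ is a real solution, uniformly small in $E$, of
\begin{equation}\label{res}
\ii\dot y_n=(n^2+\sigma_n)y_n+Z_n(y),\qquad\dot\beta=\nu(y),
\end{equation}
then $\tilde\beta=\beta+\ii B(y)$ is real and $u=R_{\tilde\beta\bn}\Psi(y)$ solves \eqref{eq}. Moreover $\dd\tilde\beta/\dd t$ is the spatial mean of $f_1(|u|^2)$.
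\end{prop}

The proof is in Section \ref{s8}. We denote by $\mathcal Y$ the vector field of \eqref{res}, always understood coordinate by coordinate.

\subsection{Vector fields and norms}
Polar coordinates are singular where an action vanishes, so we use redundant angles. Let $\Theta=\ell^\infty\times\mathbb C\times\mathbb C$ with the maximum norm. Write $\theta=(\vartheta,\tau,\beta)$ and $\Theta_0=\{\tau=0\}$. At real points put
$$\pi(z,\theta)=(\epsilon R_{\vartheta+\tau\bn^2}z,\ \beta).$$
This map is invariant under $G_\psi(z,\theta)=(R_\psi z,\theta-(\psi,0,0))$ for real $\psi\in\ell^\infty$. We extend $S$ by $S(z,\theta)=(Sz,-\theta)$. For finitely supported $k\in\Z^\Z$ put
$$k\cdot\theta=\sum k_n(\vartheta_n+\tau n^2),\qquad|k|_1=\sum|k_n|,\qquad|k|=|k|_1+\Big|\sum k_nn^2\Big|.$$

Let $\K$ be the group of those $k$ with $\sum k_n=\sum nk_n=0$. The \emph{legs} of $k$ are the sites $n$, each counted $|k_n|$ times. Let $l_1\ge l_2\ge\cdots$ be their sizes $\la n$. Every nonzero $k\in\K$ has at least four legs. For $0<\eta\le1$ define
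$$w_\eta(0)=1,\qquad w_\eta(k)=\prod_{i=1}^4\max\{1,\eta l_i^b\}^{1/4}.$$
This weight is nondecreasing in $\eta$. For $0<\lambda<1$ and $k\neq0$ it satisfies
\begin{equation}\label{w}
w_\eta(k+k')\le w_\eta(k)w_\eta(k'),\qquad
w_{\lambda\eta}(k)\min\big\{1,\lambda\max\{1,\eta l_4^b\}\big\}\le\lambda w_\eta(k).
\end{equation}
The first inequality holds because the legs of $k+k'$ are among those of $k$ and $k'$. For the second, put $r=\max\{1,\eta l_4^b\}$. Replacing $\eta$ by $\lambda\eta$ multiplies each of the four maxima by at most $\max\{1/r,\lambda\}$, and $\max\{1/r,\lambda\}\min\{1,\lambda r\}=\lambda$.

For a real point $\xi=(z_*,\sigma_*)$ put
$$\D(\xi,r)=\{(R_\psi z,\sigma):\ \psi\text{ real},\ \|z-z_*\|<r,\ \|\sigma-\sigma_*\|_\infty<r\}.$$
This set is open and connected. It is invariant under $S$, because $Sz_*$ is a rotation of $z_*$. A \emph{field} on $\D$ is a vector field in the variables $(z,\theta)$ of the form
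$$X=\sum_{k\in\K}e^{\ii k\cdot\theta}X_k(z,\sigma),\qquad X_k=(Y_k,\phi_k):\D\to E\times\Theta_0\ \text{ holomorphic},$$
which is real at real points and invariant under all $G_\psi$. The invariance means
\begin{equation}\label{E}
Y_k(R_\psi z)=e^{\ii k\cdot\psi}R_\psi Y_k(z),\qquad\phi_k(R_\psi z)=e^{\ii k\cdot\psi}\phi_k(z).
\end{equation}
A field is \emph{even} if $S_*X=X$. It is \emph{reversible} if $S_*X=-X$, that is,
\begin{equation}\label{R}
Y_{-k}(Sz)=-SY_k(z),\qquad\phi_{-k}(Sz)=\phi_k(z).
\end{equation}

Since $s>s_*$, we can fix $p\in(\frac13,\frac12)$ such that
\begin{equation}\label{p}
\varrho:=p(s-\kappa)>1,\qquad2\varrho>1+\tfrac32b.
\end{equation}
We use the scaled norm $|(z,\sigma,\theta)|_\eta=\max\{\|z\|/\eta,\|\sigma\|_\infty/\eta,\|\theta\|\}$ and the quasi-norm
$$\|X\|_{\eta,\D,\mu}=\Big(\sum_{k\in\K}e^{p\mu|k|}w_\eta(k)\sup_\D|X_k|_\eta^p\Big)^{1/p}.$$
Its $p$-th power is subadditive. Since $p<1$, it bounds $|X|_\eta$ on $\D\times\{\|\im\theta\|<\mu\}$. We write $[F,X]=\dd X\,F-\dd F\,X=\mathrm{ad}_FX$.

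\begin{lem}\label{Lie}
Let $F,X$ be fields on $\D(\xi,8\eta)$, and let $\|\cdot\|$ denote $\|\cdot\|_{\eta,\D(\xi,8\eta),\mu}$. Let $0<\delta\le1/4$ and $\mu\ge1$. Then
\begin{equation}\label{ad}
\frac1{m!}\|\mathrm{ad}_F^mX\|_{\eta,\D(\xi,7\eta),\mu-\delta}\le\Big(\frac{9\|F\|}\delta\Big)^m\|X\|.
\end{equation}
If $\|F\|\le\delta/100$, then on $\D(\xi,6\eta)\times\{\|\im\theta\|<\mu-2\delta\}$ the flow $\Gamma^t$ of $F$ satisfies, for $|t|\le1$ and in the scaled norm,
\begin{equation}\label{flow}
|\Gamma^t-\id|_\eta\le\|F\|,\qquad\|\dd\Gamma^t-\mathrm{Id}\|\le\|F\|/\delta.
\end{equation}
\end{lem}

\begin{proof}
Reduce the radius by $\delta\eta$. By Cauchy's estimate, the bracket of $e^{\ii k\cdot\theta}F_k$ and $e^{\ii k'\cdot\theta}X_{k'}$ is $e^{\ii(k+k')\cdot\theta}$ times a function bounded by
$$(|k|+|k'|+2/\delta)\sup|F_k|_\eta\,\sup|X_{k'}|_\eta.$$
Reducing $\mu$ by $\delta$ turns the first factor into $3/\delta$. Take $p$-th powers and sum, using \eqref{w}. This bounds the norm of $[F,X]$ by $3\delta^{-1}\|F\|\|X\|$. Applying this $m$ times with $\delta/m$ gives \eqref{ad}.

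The flow exists for complex $|t|\le2$ on $\D(\xi,7\eta)\times\{\|\im\theta\|<\mu-\delta\}$, and moves points by at most $|t|\|F\|$. Cauchy's estimate gives \eqref{flow}.
\end{proof}

\subsection{The initial field}
Sort the monomials of $\epsilon^{-1}(-\ii Z(\epsilon z),\ii Z(\epsilon Sz))$ and of $\nu(\epsilon z)$ according to \eqref{E}. For instance, a monomial $z^\bj$ of $Z_n$ belongs to $k=e_n-\sum\iota_ie_{n_i}$. This defines $Y_k$ and $\phi_k=(0,0,\nu_k)$, and hence a reversible field $X^{(0)}$. Let $N^{(0)}$ be the constant vector field $\dot z=0$, $\dot\theta=(\sigma,1,0)$. By construction,
\begin{equation}\label{conj0}
\dd\pi\,(N^{(0)}+X^{(0)})=\mathcal Y\circ\pi\quad\text{at real points.}
\end{equation}

\begin{lem}\label{init}
On the domain $\{\|z\|<4,\ \|\sigma\|_\infty<2\}$, the field $X^{(0)}$ has norm at most $C\epsilon^2$ with $\eta=1$ and $\mu=2$.
\end{lem}

\begin{proof}
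We treat $Z$. The series $\nu$ is handled like the first case below.

To a monomial of degree $d$ in $Z_n$ attach the $d+1$ signed indices $(\iota_i,n_i)$ and $(-,n)$. Delete pairs $(+,l),(-,l)$ for as long as possible, starting with the output if it has a partner. The remaining indices are the legs of $k$. Resonance gives $|k|\le5(d+1)$. Group together the monomials that have the same degree, the same signs, the same positions and values of the legs, and the same position for the partner of the output.

We claim that each group contributes to $Y_k$ a term of norm at most
\begin{equation}\label{group}
C^d\epsilon^{d-1}\prod_{i\ge3}l_i^{-(s-\kappa)}.
\end{equation}
Indeed, $\la l^\kappa|z_l^\pm|\le4\la l^{-(s-\kappa)}e^{-a(l)}$. So each deleted input, other than the partner of the output, can be summed freely at the cost of a constant. There are two cases.
\begin{itemize}
\item If the output was deleted, the $n$-th component is at most $C^d\epsilon^{d-1}|z_n^+|\prod_il_i^{-(s-\kappa)}$.
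\item If the output is a leg, only one component is nonzero. By subadditivity of $a$, the norm is at most $C^d\epsilon^{d-1}\la n^{2(s-\kappa)}\prod_il_i^{-(s-\kappa)}$. Since $k$ has zero momentum, $\la n^2\le l_1^2\le d\,l_1l_2$.
\end{itemize}
This proves \eqref{group}.

We now sum the $p$-th powers of \eqref{group}, with weight $e^{2p|k|}w_1(k)$, over all groups of degree $d$. There are at most $C^d$ choices for the signs, the positions, the positions of the four largest legs and the value of $\Delta$. This already settles $k=0$. For $k\ne0$, fix these choices and all legs except the three largest. Lemma \ref{count}, with $H=5(d+1)l_4$, leaves at most $C_\varsigma H^\varsigma$ choices for these three, for any $\varsigma>0$. It also gives $l_1l_2l_3l_4\le CH^6$, so $w_1(k)\le CH^{3b/2}$. Since $l_3\ge l_4$, the sum is at most
$$C^d\epsilon^{p(d-1)}\Big(\sum_n\la n^{\varsigma+3b/2-2\varrho}\Big)\Big(\sum_n\la n^{-\varrho}\Big)^d.$$
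Both series converge for small $\varsigma$, by \eqref{p}. Summing over $d\ge3$ proves the lemma.
\end{proof}

\section{The homological equations}\label{s3}

Fix $\alpha\in(1,\frac1p-1)$, so that $\alpha<2$, and put $\gamma=\frac12(1-p-\alpha p)>0$. This section and the next describe one step of the iteration. Let
$$\lambda=\eta^{(\alpha-1)/6},\qquad\eta_+=\lambda\eta,\qquad0<\delta\le1/4,\qquad\mu-2\delta\ge1,$$
and assume that $\lambda/\delta$ is sufficiently small. On $\D=\D(\xi,4\eta)$ consider $N+X$, where
\begin{equation}\label{H}
N=(0,\omega),\quad\omega=(\sigma,1,0)+\hat\omega(z,\sigma),\quad\|\dd\hat\omega\|\le\tfrac1{100},\quad\|X\|_{\eta,\D,\mu}\le\eta^\alpha.
\end{equation}
Here $(0,\hat\omega)$ and $X$ are reversible fields. In particular $\hat\omega$ is invariant under $R_\psi$ and $S$. The differential $\dd\hat\omega$ is taken in $(z,\sigma)$, with the maximum norm.

Let $\xi'$ be a real point with $\|\xi'-\xi\|\le\eta$, and put $\D'=\D(\xi',8\eta_+)\subset\D(\xi,2\eta)$. Define the resonant set
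\begin{equation}\label{Rset}
\mathcal R=\{k\in\K\setminus\{0\}:\ |k\cdot\omega(\xi')|\le10\eta_+|k|_1\}.
\end{equation}
Split $X=X_0+X^{\mathrm r}+X^{\mathrm{nr}}$, where $X_0$ is the term with $k=0$ and $X^{\mathrm r}$ collects the terms with $k\in\mathcal R$. On $\D'$ the difference $\omega-\omega(\xi')$ lies in $\Theta_0$ and has norm at most $9\eta_+$. Hence $|k\cdot\omega|\ge\eta_+$ on $\D'$ for every $k$ that occurs in $X^{\mathrm{nr}}$.

We solve $[F,N]=-X^{\mathrm{nr}}$. For $F_k=(F_k^z,F_k^\theta)$ this reads
$$\ii(k\cdot\omega)F_k^z=Y_k,\qquad\ii(k\cdot\omega)F_k^\theta=\phi_k+\dd_z\omega\,F_k^z.$$
Since $\mathcal R=-\mathcal R$, these formulas define an even field $F$ on $\D'$. They give $|F_k|_{\eta_+}\le2\eta_+^{-1}|X_k|_{\eta_+}$. Passing from $\eta$ to $\eta_+$ increases the scaled norm by at most $\lambda^{-1}$ and does not increase the weight. Therefore
\begin{equation}\label{F}
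\|X\|_{\eta_+,\D',\mu}\le\lambda^{-1}\eta^\alpha,\qquad\|F\|_{\eta_+,\D',\mu}\le2\lambda^{-2}\eta^{\alpha-1}=2\lambda^4.
\end{equation}

\section{The new vector field}\label{s4}

Let $\Gamma=\Gamma^1$ be the time-one map of $F$. It preserves real points and commutes with every $G_\psi$. On $\D(\xi',6\eta_+)\times\{\|\im\theta\|<\mu-2\delta\}$, Taylor's formula for $t\mapsto(\Gamma^t)^*(N+X)$ gives
\begin{equation}\label{new}
\Gamma^*(N+X)=N+X_0+X_+,\qquad X_+=X^{\mathrm r}+\sum_{m\ge1}\frac1{m!}\mathrm{ad}_F^m\Big(X-\frac{X^{\mathrm{nr}}}{m+1}\Big).
\end{equation}
The field $X_+$ is reversible, because $F$ is even.

\subsection{The new normal form}
Reversibility forces the mean of $\dot z$ to be a rotation.

\begin{lem}\label{mean}
We have $Y_{0,n}^\pm=\mp\ii g_nz_n^\pm$, where $g$ is holomorphic, real at real points, and invariant under $R_\psi$ and $S$. Moreover $\|g\|_\infty\le2\eta^\alpha$ on $\D(\xi,3\eta)$.
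\end{lem}

\begin{proof}
Suppose that the ball of radius $4\eta$ about $\xi=(z_*,\sigma_*)$ meets the hyperplane $z_n^+=0$. Since $|z_{*n}^+|=|z_{*n}^-|$, the ball contains the point obtained from $\xi$ by setting $z_n^+=z_n^-=0$. Expand $Y_{0,n}^+$ in powers of $z_n^\pm$ near this point. By \eqref{E}, only the powers $(z_n^+)^{l+1}(z_n^-)^l$ occur. The section of the ball by the hyperplane is convex, so $Y^+_{0,n}$ vanishes on all of it. Hence $g_n=\ii Y_{0,n}^+/z_n^+$ is holomorphic on the ball. By \eqref{E} it is holomorphic on $\D$ and invariant under $R_\psi$.

At a real point, $Sz=R_\psi z$ for a suitable $\psi$. So $g_n\circ S=g_n$ at real points, and then everywhere by analytic continuation. Now \eqref{R} gives $Y_{0,n}^-=\ii g_nz_n^-$. Since $X_0$ is real, so is $g_n$.

Finally, $\|Y_0\|\le\eta^{1+\alpha}$. This gives $|g_n|\le2\eta^\alpha$ where $\|z_n^+e_n\|\ge\eta/2$. At the other points of $\D(\xi,3\eta)$, apply the maximum principle in $z_n^+$ on the disc $\|z_n^+e_n\|\le\eta/2$.
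\end{proof}

Put $\omega_+=\omega+\phi_0+(g,0,0)$ and $N_+=(0,\omega_+)$. By Lemma \ref{mean} and Cauchy's estimate,
\begin{equation}\label{om}
\|\omega_+-\omega\|\le3\eta^\alpha,\qquad\|\dd(\omega_+-\omega)\|\le3\lambda^6\qquad\text{on }\D(\xi,2\eta).
\end{equation}
At a real point $(z,\theta)$, with $g=g(z,\sigma)$, we have
\begin{equation}\label{vert}
N+X_0-N_+=\big(Y_0,-(g,0,0)\big)=\tfrac{\dd}{\dd t}G_{tg}(z,\theta)\big|_{t=0}.
\end{equation}
So this vector is annihilated by the differential of any map that is invariant under the $G_\psi$.

\subsection{The new perturbation}
Define
\begin{equation}\label{r}
\mathfrak r=\sum_{k\in\mathcal R}e^{p(\mu-\delta)|k|}w_{\eta_+}(k)\sup_\D|X_k|_\eta^p.
\end{equation}
The supremum is taken over the old domain, so $\mathfrak r$ depends on $\xi'$ only through $\mathcal R$. Assume that
\begin{equation}\label{good}
\mathfrak r\le\lambda^{1-\gamma}\eta^{\alpha p}.
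\end{equation}
Then \eqref{ad}, \eqref{F} and \eqref{new} give
\begin{equation}\label{Xplus}
\|X_+\|^p_{\eta_+,\D(\xi',6\eta_+),\mu-2\delta}\le\lambda^{-p}\mathfrak r+\sum_{m\ge1}\Big(\frac{18\lambda^4}\delta\Big)^{mp}\lambda^{-p}\eta^{\alpha p}
\le\Big(\lambda^\gamma+\Big(\frac{C\lambda}\delta\Big)^p\Big)\eta_+^{\alpha p}\le\eta_+^{\alpha p}.
\end{equation}

\section{Iterative lemma}\label{s5}

The parameters of the $j$-th step are
$$\eta_0=\epsilon^{1/2},\qquad\lambda_j=\eta_j^{(\alpha-1)/6},\qquad\eta_{j+1}=\lambda_j\eta_j,\qquad\delta_j=2^{-j-2},\qquad\mu_j=1+2^{-j}.$$
The sequence $\lambda_j$ decays doubly exponentially. So for fixed $K,c'>0$, the quantity $K^j\lambda_j^{c'}$ is small uniformly in $j$ when $\epsilon$ is small.

Bisect each $\Sigma_n$ repeatedly until the pieces have length at most $\eta_j$. The products of the pieces form a partition $\mathcal Q_j$ of $\Sigma$ into \emph{cubes}. It is finite because $|\Sigma_n|\to0$, and $\mathcal Q_{j+1}$ refines $\mathcal Q_j$. The $n$-th side of a cube has length at least $\min\{\eta_j/2,c_0\la n^{-b}\}$. Let $\sigma_Q$ be the centre of $Q$.

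Put $z^{(0)}(\sigma)=\epsilon^{-1}\Psi^{-1}(u^0)$ and $\theta^{(0)}=0$. By Cauchy's estimate, $z^{(0)}-u^0/\epsilon$ has norm and Lipschitz constant $O(\epsilon^2)$ on $\Sigma$. A cube $Q\in\mathcal Q_j$ will be \emph{retained} together with the following data.

\begin{enumerate}
\item[(a)] A real map $Q\ni\sigma\mapsto(z^{(j)},\theta^{(j)})$ such that $(z^{(j)},\eta_j\theta^{(j)})$ has Lipschitz constant at most $1-2^{-j-1}$. We set
$$\xi_Q=(z^{(j)}(\sigma_Q),\sigma_Q),\qquad\D_j=\D(\xi_Q,4\eta_j),\qquad\mathcal O_j=\D_j\times\{\|\im\theta\|<\mu_j\}.$$
\item[(b)] Vector fields $N^{(j)}=(0,\omega^{(j)})$ and $X^{(j)}$ that satisfy \eqref{H} with $\eta_j,\D_j,\mu_j$, and with $\|\dd\hat\omega^{(j)}\|\le(1-2^{-j})/100$.
\item[(c)] A holomorphic map $\Phi_j:\mathcal O_j\to\mathcal O_0$ that fixes $\sigma$, preserves real points and commutes with the $G_\psi$. It sends $(z^{(j)}(\sigma),\theta^{(j)}(\sigma))$ to $(z^{(0)}(\sigma),0)$, and at real points
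$$\dd(\pi\circ\Phi_j)(N^{(j)}+X^{(j)})=\mathcal Y\circ\pi\circ\Phi_j.$$
\end{enumerate}

All cubes of $\mathcal Q_0$ are retained, with $\Phi_0=\id$. This follows from \eqref{conj0} and Lemma \ref{init}, since $C\epsilon^2/\eta_0\le\eta_0^\alpha$.

\begin{lem}\label{iter}
Let $Q\in\mathcal Q_j$ be retained, and let $Q'\in\mathcal Q_{j+1}$ be contained in $Q$. Define $\mathcal R(Q')$ and $\mathfrak r(Q')$ by \eqref{Rset} and \eqref{r}, with $\xi=\xi_Q$ and $\xi'=(z^{(j)}(\sigma_{Q'}),\sigma_{Q'})$. If \eqref{good} holds, then $Q'$ carries data (a)--(c) at step $j+1$, and we retain it. Moreover $\Phi_{j+1}=\Phi_j\circ\Gamma_j$, where $\Gamma_j:\mathcal O_{j+1}\to\mathcal O_j$ satisfies
\begin{equation}\label{Gj}
|\Gamma_j-\id|_{\eta_{j+1}}\le2\lambda_j^4,\qquad\|\dd\Gamma_j-\mathrm{Id}\|\le2\lambda_j^4/\delta_j,
\end{equation}
and on $Q'$ we have
\begin{equation}\label{zj}
\big|(z^{(j+1)}-z^{(j)},\theta^{(j+1)}-\theta^{(j)})\big|_{\eta_{j+1}}\le2\lambda_j^4.
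\end{equation}
\end{lem}

\begin{proof}
Apply Sections \ref{s3} and \ref{s4}. Put $\Gamma_j=\Gamma$, $N^{(j+1)}=N_+$, $X^{(j+1)}=X_+$ and
$$(z^{(j+1)},\theta^{(j+1)})=\Gamma^{-1}(z^{(j)},\theta^{(j)}).$$
This makes sense, because $(z^{(j)}(\sigma),\sigma)$ is within $\eta_{j+1}$ of $\xi'$ for $\sigma\in Q'$. The bounds \eqref{flow} and \eqref{F} give \eqref{Gj} and \eqref{zj}. In particular $\D_{j+1}\subset\D(\xi',5\eta_{j+1})$, and $\Gamma_j$ maps $\mathcal O_{j+1}$ into $\mathcal O_j$.

By (a), the map $\sigma\mapsto(z^{(j)},\sigma,\theta^{(j)})$ has Lipschitz constant at most $1/\eta_{j+1}$ for the norm $|\cdot|_{\eta_{j+1}}$. So by \eqref{flow}, the Lipschitz constant in (a) grows by at most $2\lambda_j^4/\delta_j\le2^{-j-2}$. Property (b) follows from \eqref{om} and \eqref{Xplus}. Property (c) follows from \eqref{new} and \eqref{vert}, since $\pi\circ\Phi_{j+1}$ is invariant under the $G_\psi$.
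\end{proof}

\section{Measure estimate}\label{s6}

On a retained cube $Q\in\mathcal Q_j$ put $\Lambda_j(\sigma)=\omega^{(j)}(z^{(j)}(\sigma),\sigma)$. By (a) and (b), the map $\Lambda_j(\sigma)-(\sigma,1,0)$ takes values in $\Theta_0$ and has Lipschitz constant at most $1/100$.

\begin{lem}\label{sub}
Let $k\in\Z^\Z\setminus\{0\}$ be finitely supported, and suppose that $\sum_{\la n\le l}|k_n|\ge|k|_1/4$. Then for all $h>0$ and $r\in\R$,
$$\PP\big(|k\cdot\Lambda_j-r|\le h|k|_1\ \big|\ Q\big)\le C|k|_1\frac h{\eta_j}\max\{1,\eta_jl^b\}.$$
\end{lem}

\begin{proof}
Let $v_n=\operatorname{sign}k_n$ if $\la n\le l$, and $v_n=0$ otherwise. Along a line $\sigma+tv$, the function $k\cdot\Lambda_j$ increases at rate at least $|k|_1(\frac14-\frac1{100})\ge|k|_1/5$. So each such line meets the set in question for a set of $t$ of measure at most $10h$.

Fix the coordinates outside the support of $v$. Every line enters the remaining finite dimensional box through one of at most $|k|_1$ faces, one for each $n$ with $v_n\ne0$. By Fubini's theorem, the lines entering through the $n$-th face contribute a relative measure at most $10h$ divided by the $n$-th side. That side is at least $\min\{\eta_j/2,c_0l^{-b}\}$.
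\end{proof}

\begin{lem}\label{meas}
Let $\Pi_\infty$ be the set of $\sigma$ whose cubes are retained at every step. Then $\PP(\Pi_\infty)\ge1-C\lambda_0^{\gamma/2}$.
\end{lem}

\begin{proof}
Let $Q\in\mathcal Q_j$ be retained, and let $Q'\in\mathcal Q_{j+1}$ be the cube containing a random $\sigma\in Q$. If $k\in\mathcal R(Q')$, then $|k\cdot\Lambda_j(\sigma)|\le11\eta_{j+1}|k|_1$. At most three legs of $k$ are larger than $l_4$, and $|k|_1\ge4$. So Lemma \ref{sub} applies with $l=l_4$ and gives
$$\PP(k\in\mathcal R(Q')\mid Q)\le C|k|_1\min\big\{1,\lambda_j\max\{1,\eta_jl_4^b\}\big\}.$$
The other factors in \eqref{r} do not depend on $Q'$. By \eqref{w} and the bound $|k|_1e^{-p\delta_j|k|}\le C/\delta_j$, we obtain
$$\mathbb E(\mathfrak r(Q')\mid Q)\le C\delta_j^{-1}\lambda_j\|X^{(j)}\|^p_{\eta_j,\D_j,\mu_j}\le C\delta_j^{-1}\lambda_j\eta_j^{\alpha p}.$$
By Markov's inequality, \eqref{good} fails with conditional probability at most $C\delta_j^{-1}\lambda_j^\gamma$. It remains to sum over $j$.
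\end{proof}

\section{Proof of the main theorem}\label{s7}

\subsection{Convergence and almost periodic dynamics}
Fix $\sigma\in\Pi_\infty$. By \eqref{zj} and \eqref{om}, the limits $z^{(\infty)}$, $\theta^{(\infty)}$ and $\Lambda_\infty=\lim\Lambda_j=(\omega',1,\bar\omega)$ exist, and
\begin{equation}\label{lim}
\|z^{(\infty)}-z^{(j)}\|+\|\Lambda_\infty-\Lambda_j\|\le C\lambda_j^5\eta_j,\qquad\|\theta^{(\infty)}-\theta^{(j)}\|\le C\lambda_j^4.
\end{equation}
In particular $(z^{(\infty)},\sigma)\in\D_j$ for all $j$.

We have $|\cdot|_{\eta_j}\le|\cdot|_{\eta_{j+1}}$. So by \eqref{Gj}, $\dd\Phi_j$ has norm at most $2$ as a map from $|\cdot|_{\eta_j}$ to $|\cdot|_{\eta_0}$. Integrating along the flow that defines $\Gamma_j$ gives $|\Phi_{j+1}-\Phi_j|_{\eta_0}\le4\lambda_j^4$. Hence, uniformly for $\|\im\theta\|<1$,
\begin{equation}\label{Phi}
\Phi_j(z^{(\infty)},\theta)\to\Phi(\theta)=\big(z^{(\infty)}+A^z,\ \theta+(A^\vartheta,0,A^\beta)\big),\qquad\|A^z\|+\|A^\vartheta\|+|A^\beta|\le C\lambda_0^4,
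\end{equation}
where the functions $A^z,A^\vartheta,A^\beta$ are holomorphic in $\theta$. By (c) and \eqref{lim}, $\Phi(\theta^{(\infty)})=(z^{(0)},0)$.

Each generator $F$ depends on $\theta$ through an absolutely convergent series in $e^{\ii k\cdot\theta}$, $k\in\K$. We apply continuous dependence on parameters to its flow, and pass to the uniform limit. It follows that for real $\theta$, the functions $A^z,A^\vartheta,A^\beta$ depend only on $\psi=\vartheta+\tau\bn^2\in\T^\Z$, are continuous in $\psi$, and are invariant under $\psi\mapsto\psi+\beta\bn$.

For real $\theta$ we have
$$\big|(0,\Lambda_\infty)-(N^{(j)}+X^{(j)})(z^{(\infty)},\theta)\big|_{\eta_j}\le C\lambda_j^5\eta_j+\eta_j^\alpha\to0.$$
By (c), the curve $t\mapsto\pi\Phi_j(z^{(\infty)},\theta+t\Lambda_\infty)$ therefore solves \eqref{res} up to an error that tends to zero, uniformly in $t$, in each coordinate. We pass to the limit in the integrated equations. Thus $t\mapsto\pi\Phi(\theta+t\Lambda_\infty)$ solves \eqref{res}.

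Now put
$$y(\psi)=\epsilon R_{\psi+A^\vartheta(\psi)}\big(z^{(\infty)}+A^z(\psi)\big),\qquad\tilde U(\psi)=\Psi(y(\psi)),\qquad h(\psi)=A^\beta(\psi)+\ii B(y(\psi)).$$
Then $\tilde U(\psi+\beta\bn)=R_{\beta\bn}\tilde U(\psi)$ and $h(\psi+\beta\bn)=h(\psi)$. Define
$$U(\varphi)=\tilde U(\varphi+h(\varphi)\bn),\qquad\omega=\bn^2+\omega'+\bar\omega\bn.$$
By Proposition \ref{NF}, with $\varphi=\psi+\beta\bn$, every curve $t\mapsto U(\varphi+t\omega)$ solves \eqref{eq}. The map $U$ is bounded in $\ell^\infty_{s,0}$ and continuous in each coordinate, so it is continuous into $H^1$.

The map $\varphi\mapsto\varphi+h(\varphi)\bn$ is a homeomorphism of $\T^\Z$, with inverse $\varphi\mapsto\varphi-h(\varphi)\bn$. So $U$ and $\tilde U$ have the same image. This image contains $\Psi(\epsilon z^{(0)})=u^0$. A shift of the origin of $\T^\Z$ gives (i).

By \eqref{lim} and \eqref{Phi},
\begin{equation}\label{close}
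\|R_{-\psi}\tilde U(\psi)-u^0\|\le C\epsilon\lambda_0^4\qquad\text{for }\psi\in\ell^\infty,\ \|\im\psi\|_\infty<1.
\end{equation}
Since $\lambda_0$ is a positive power of $\epsilon$, this gives (ii) for small $c$.

\subsection{Frequencies and full dimension}
The bounds in (iii) follow from \eqref{lim} with $j=0$. Fix a finitely supported $k\ne0$ and $r\in\R$. If $k\cdot\Lambda_\infty=r$, then $|k\cdot\Lambda_j-r|\le C\lambda_j^5\eta_j|k|_1$. By Lemma \ref{sub}, this has probability at most $C_k\lambda_j^5$ for every $j$. So $k\cdot\Lambda_\infty\ne r$ almost surely. We have
$$\sum k_n\omega_n=k\cdot\Lambda_\infty+\bar\omega\sum nk_n.$$
This settles the case $\sum nk_n=0$.

Suppose that $f_1$ is linear. The mass is conserved, by \eqref{mass} below. So by Proposition \ref{NF}, $\dd\tilde\beta/\dd t=f_1'(0)\sum|u_n^0|^2$ along the solution through $u^0$. Since $\tilde\beta=\bar\omega t+O(1)$, the number $\bar\omega$ equals this constant and does not depend on $\sigma$. Thus all $k\ne0$ are covered. We obtain $\Pi$ by removing countably many null sets from $\Pi_\infty$. Lemma \ref{meas} gives $\PP(\Pi)\ge1-\epsilon^c$.

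Under the hypothesis of (iv), \eqref{close} lets us write $\tilde U_n(\psi)=u_n^0e^{-\ii\psi_n+\zeta_n(\psi)}$. Here $\zeta$ is holomorphic and periodic, and $\|\zeta\|_\infty\le C\lambda_0^4$ on the strip. By Cauchy's estimate, $\zeta$ is a contraction on real $\ell^\infty$. Hence $\psi\mapsto\psi-\im\zeta(\psi)$ induces a bijection of $\T^\Z$. It is continuous, so it is a homeomorphism. This proves the first claim of (iv), and the second then follows from (ii). Theorem \ref{B} is proved.

For Theorem \ref{A}, take $b=1$, $\kappa=1/2$, $s=M/2>3$, $q=\infty$, $a=0$, $\epsilon=2^{-j}$ and $u_n^0=\epsilon\la n^{-s}$, and apply the Borel--Cantelli lemma. \qed

\section{Removal of the derivative and of the non-resonant terms}\label{s8}

In this section we prove Proposition \ref{NF}. We identify a series $A$ with the function $\sum A_ne^{\ii nx}$ of $u=\sum z_n^+e^{\ii nx}$ and $\bar u=\sum z_n^-e^{-\ii nx}$. Its \emph{majorant} is
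$$\underline A(\zeta)=\sum_d\zeta^d\sup\{|A(\bj)|/W(\bj):\ \bj\text{ of degree }d,\ \|\sigma\|_\infty<2\},$$
and $\ll$ denotes coefficientwise inequality. For $P$ of charge $1$, let $L_P$ be the derivation with $L_Pz_n^+=P_n(z)$ and $L_Pz_n^-=-P_n(Sz)$.

When one monomial is substituted into another, the intermediate index is determined and the weights $W$ multiply. Hence
\begin{equation}\label{maj}
\underline{A\circ P}\ll\underline A\circ\underline P,\qquad\underline{L_PA}\ll\underline A'\,\underline P,\qquad\underline{A_1A_2}\ll2\,\underline{A_1}\,\underline{A_2}.
\end{equation}
So $\B$ is stable under products, under composition, and under inversion of maps $z+O(z^3)$. It is also stable under bounded Fourier multipliers. Since $W\ge1/d$, it contains every series whose coefficients are bounded by $C^d$. The relation $n=\sum\iota_in_i$ gives, for each $i$,
\begin{equation}\label{mom}
\la{n_i}^2\le d\la n\la{n_1}\cdots\la{n_d},\qquad\text{and}\qquad\la{n_i}\le d\la nW(\bj)\quad\text{if }\kappa\ge\tfrac12.
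\end{equation}

Put $\Omega_n=n^2+\sigma_n$ and $\Delta_\sigma(\bj)=\sum\iota_i\Omega_{n_i}-\Omega_n$. For scalar series the term $-\Omega_n$ is omitted. In both cases $|\Delta_\sigma-\Delta|\le2(d+1)$.

We compute with formal series and check convergence at the end. If $\kappa=0$, the first two steps are not needed, and we take $m=0$.

\subsection{The gauge transformation}
Let $[\,\cdot\,]$ be the spatial mean, and let $\partial^{-1}$ be the zero-mean primitive of the zero-mean part. Put
$$\rho=|u|^2,\qquad J=\im(\bar uu_x),\qquad m=[f_1(\rho)],\qquad\chi=\tfrac12\partial^{-1}f_1(\rho),\qquad v=e^{\ii\chi}u.$$
Since $|v|=|u|$, both $u\mapsto v$ and its inverse belong to $\B$. Equation \eqref{eq} gives
\begin{equation}\label{mass}
\rho_t=-2J_x+2\im(\bar u\,V\ast u)-(f_1+\rho f_2)\rho_x.
\end{equation}
Therefore
$$\chi_t=-f_1'J+[f_1'J]+\partial^{-1}(f_1''\rho_xJ)+\partial^{-1}\big(f_1'\im(\bar u\,V\ast u)\big)-\tfrac12\partial^{-1}\big(f_1'(f_1+\rho f_2)\rho_x\big).$$
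Here $\overline{V\ast u}$ stands for $\sum\sigma_nz_n^-e^{-\ii nx}$. Writing everything in terms of $-\ii\partial_x$ shows that $\ii\chi$, $\chi_x$ and $\chi_t$ have real coefficients.

All terms of $\chi_t$ except the first belong to $\B$. For $[f_1'J]$ this follows from \eqref{mom} with $n=0$. The next term is present only if $\kappa=1$. Its two derivatives fall on different factors, so its coefficients are at most $C^d\la{n_i}\la{n_{i'}}/\la n$ with $i\ne i'$. The last two terms have coefficients at most $C^d$.

We now use
$$\ii v_t+v_{xx}=e^{\ii\chi}\big(\ii u_t+u_{xx}+2\ii\chi_xu_x+(\ii\chi_{xx}-\chi_x^2-\chi_t)u\big),$$
together with
$$2\ii\chi_xu_x=\ii(f_1-m)u_x,\qquad(\ii\chi_{xx}+f_1'J)u=\ii f_1'u^2\bar u_x.$$
We obtain
\begin{equation}\label{gauged}
\ii\dot v_n=(\Omega_n+mn)v_n+T_n(v)+P_n(v),\qquad T=\ii(f_1'-f_2)(|v|^2)\,v^2\bar v_x,
\end{equation}
where $P\in\B$ and $P=O(z^3)$. The scalar series $m$ belongs to $\B$ and satisfies $m\circ S=m$.

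\subsection{The remaining derivative}
List the differentiated factor of $T$ first. Then $\iota_1=-$ and $|T(\bj)|\le C^d|n_1|$. We split $T=T'+T''$ so that
\begin{equation}\label{split}
T''\in\B,\qquad|\Delta_\sigma(\bj)|\ge\tfrac13|n_1|\la n>0\quad\text{for the monomials of }T'.
\end{equation}

If $\kappa=1$, let $T'$ consist of the monomials with $|n_1|\ge8\sum_{i\ge2}\la{n_i}$. For these,
$$|\Delta_\sigma|\ge n_1^2-\frac{n_1^2}{64}-2(d+1)\ge\frac{n_1^2}2,\qquad\la n\le\frac98|n_1|.$$
For the other monomials, $\la n\le9d\prod_{i\ge2}\la{n_i}$, and so $|n_1|\le9dW$.

If $\kappa=1/2$, then $T$ is cubic and $\Delta=2(nn_1-n_2n_3)$. Let $T'$ consist of the monomials with $|nn_1|\ge8\la{n_2}\la{n_3}$. For these, $|\Delta_\sigma|\ge\frac34|nn_1|$. For the others, $|n_1|\la n\le8\la{n_2}\la{n_3}$, also when $n=0$, and so $|n_1|\le3W$. This proves \eqref{split}.

Define $A(\bj)=-T'(\bj)/\Delta_\sigma(\bj)$. Then $|A(\bj)|\le C^d/\la n$, and so $A\in\B$. The variable $v'=v+A(v)$ satisfies
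$$\ii\dot v'_n=(\Omega_n+mn)v'_n+(T''+P+L_PA+L_TA)_n.$$
A coefficient of $L_TA$ of degree $d$ is a sum of at most $d^2$ products $\pm A(\bj)T(\bj')$, where the output $l$ of $\bj'$ is an input of $\bj$. Applying \eqref{mom} twice gives
$$|A(\bj)T(\bj')|\le C^d\,\frac{\la l}{\la n}\,W(\bj')\le C^dW(\bj)W(\bj').$$
So $L_TA\in\B$.

Express $m$ and the nonlinearity in terms of $v'$, and keep the names $m$ and $P$. Both are compatible with translations. So $v'=R_{\tilde\beta\bn}\tilde v$ is a solution whenever
\begin{equation}\label{semi}
\ii\dot{\tilde v}_n=\Omega_n\tilde v_n+P_n(\tilde v),\qquad\dot{\tilde\beta}=m(\tilde v).
\end{equation}
Here $P,m\in\B$, $P=O(z^3)$, $m=O(z^2)$ and $m\circ S=m$.

\subsection{The non-resonant terms}
The substitution $\tilde v=y+H(y)$, $\tilde\beta=\beta+\ii B(y)$ conjugates \eqref{res} to \eqref{semi} if
$$\Delta_\sigma H+Z=K:=P\circ(\id+H)-L_ZH,\qquad\Delta_\sigma B+\nu=K_1:=m\circ(\id+H)-L_ZB.$$
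Here $\Delta_\sigma$ acts by multiplying coefficients. The parts of degree $d$ of $K$ and $K_1$ involve only parts of lower degree of the unknowns.

We proceed by induction on the degree. Let $Z$ and $\nu$ be the resonant parts of $K$ and $K_1$. Let $H$ and $B$ be the non-resonant parts divided by $\Delta_\sigma$. The same induction gives $\nu\circ S=\nu$ and $B\circ S=-B$. In particular $\ii B$ is real at real points.

On non-resonant monomials $|\Delta_\sigma|\ge2(d+1)$. Hence $\underline Z$, $\underline H$ and $\zeta\underline H'$ are all $\ll\underline K$. Likewise $\underline\nu$, $\underline B$ and $\zeta\underline B'$ are all $\ll\underline{K_1}$. Write $\underline K=\zeta r$. Then \eqref{maj} gives
$$r\ll\zeta^{-1}\underline P(\zeta+\zeta r)+r^2,\qquad\underline{K_1}\ll\underline m(\zeta+\zeta r)+r\,\underline{K_1}.$$
By the implicit function theorem, the corresponding equations have analytic solutions that vanish at $\zeta=0$. By induction on the degree, these solutions majorize $r$ and $\underline{K_1}$. So $H,Z,B,\nu\in\B$. Let $\Psi$ be the composition of $\id+H$ with the maps $v'\mapsto v$ and $v\mapsto u$.

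It remains to justify the formal identities along solutions. Fix the output $n$. By \eqref{mom}, $\sum_i|\Omega_{n_i}|\le C_nd^2\prod_i\la{n_i}$. So the series obtained by differentiating $\Psi_n(y)$ and $B(y)$ in time, and by substituting $\Psi(y)$ into the $n$-th component of \eqref{eq}, have coefficients at most $C_nC^d\prod_i\la{n_i}^{1+\kappa}$. Since $s>2+\kappa$, we have
$$\sum_l\la l^{1+\kappa}\sup_t|y_l(t)|\le C\sup_t\|y(t)\|.$$
Thus all these series converge absolutely and uniformly in time. This proves Proposition \ref{NF}. \qed

\appendix
\section{A counting lemma}

The argument below is that of \cite{Bou93}.

\begin{lem}\label{count}
Let $\iota_1,\iota_2,\iota_3$ be signs and $H\ge1$. Let $A,B$ be integers with $|A|\le H$ and $|B|\le H^2$. Consider the integer solutions of
$$\sum_{i=1}^3\iota_in_i=A,\qquad\sum_{i=1}^3\iota_in_i^2=B,\qquad n_i\ne n_{i'}\ \text{ whenever }\iota_i\ne\iota_{i'}.$$
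For every $\varsigma>0$ there are at most $C_\varsigma H^\varsigma$ of them. Each satisfies $\max|n_i|\le5H^2$ and $\min|n_i|\le2H$.
\end{lem}

\begin{proof}
Up to symmetry, the signs are $(+,+,-)$ or $(+,+,+)$. In the first case
$$2(n_1-A)(n_2-A)=A^2-B.$$
The factors $n_1-A=n_3-n_2$ and $n_2-A=n_3-n_1$ are nonzero, and their product is at most $H^2$ in modulus. The size bounds follow, and the divisor bound gives the count.

In the second case $|n_i|\le H$. With $x_i=3n_i-A$ we have
$$2(x_1^2+x_1x_2+x_2^2)=9B-3A^2.$$
The number of representations of a positive integer by $x_1^2+x_1x_2+x_2^2$ is at most six times its number of divisors, and $0$ has one representation.
\end{proof}

\end{document}
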